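\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\OPT}{\mathtt{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Div}{\ \mathrm{div}\ }

\begin{document}
\title{Static Dictionaries with Logarithmic and Constant Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A static dictionary stores $n$ keys from $[U]$, each with a value from $[\sigma]$.
It requires at least $\OPT:=\lceil\lg\binom Un+n\lg\sigma\rceil$ bits.
The smallest known dictionaries with constant query time use $\OPT+\poly\lg n$ bits.
Yu~\cite{Yu20} achieved this with expected constant time, and Hu, Liang, Yu, Zhang and Zhou~\cite{HLY25} with worst-case constant time.

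For all $U\geq 2n$, we give a \emph{deterministic} dictionary of
\[
  \OPT+\tfrac12\lg n+7
\]
bits with worst-case constant query time.
Like its predecessors, it uses an input-independent lookup table on a word RAM, of size $n^\epsilon$ when $U,\sigma\leq\poly\,n$.
In the cell-probe model it needs no table.

We also give a cell-probe dictionary that uses a shared random seed of $O(\lg U)$ bits, never errs, and has the optimal expected size $\OPT+O(1)$.
Its queries make $O(1)$ probes in the worst case when $U\geq n^{1+\Omega(1)}$, and $O(\lg\lg U)$ probes for all parameters.
\end{abstract}

\section{Introduction}

The input of the \emph{static dictionary} problem is a set $S\subseteq[U]$ of $n$ keys, together with a value in $[\sigma]$ for each key.
A query $x\in[U]$ asks for the value of $x$, or for $\bot$ if $x\notin S$.
For $\sigma=1$ this is the \emph{membership} problem.
The answers determine the input, so a dictionary needs
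\[
  \OPT:=\left\lceil\lg\binom Un+n\lg\sigma\right\rceil
\]
bits. Whatever it uses beyond that is its \emph{redundancy}.
We ask how small the redundancy can be when queries take constant time.

For $U,\sigma\leq\poly\,n$, the known answers are as follows.
P\v{a}tra\c{s}cu~\cite{Pat08} solved membership with redundancy $n/\poly\lg n$.
Yu~\cite{Yu20} reduced the redundancy to $\poly\lg n$, given a lookup table of size $n^\epsilon$.
His queries take constant time in expectation and polylogarithmic time in the worst case, and all but one of his extra bits are random bits independent of the input.
Hu, Liang, Yu, Zhang and Zhou~\cite{HLY25} then obtained redundancy $\poly\lg n$ with constant time in the worst case.
On a word RAM, their dictionary needs a random hash function of $n^\epsilon$ bits in addition to the table.
To our knowledge this is the best previous bound, even in the cell-probe model.

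\subsection{Our contributions}

Our first dictionary wastes only a constant number of words and uses no randomness.

\begin{theorem}\label{thm_det}
Let $\epsilon>0$ be a constant and $U\geq2n$.
There is a deterministic dictionary of at most
\[
  n\lg\frac Un+(U-n)\lg\frac U{U-n}+n\lg\sigma+5\ \leq\ \OPT+\frac12\lg n+7
\]
bits that answers every query in constant time on a RAM with word size $w=\Omega(\lg U+\lg\sigma)$.
The query algorithm uses a lookup table of size $O((U\sigma)^\epsilon)$ that depends only on $U,n,\sigma$ and $\epsilon$.
\end{theorem}

For $U,\sigma\leq\poly\,n$, the table can be given size $n^\epsilon$, as in~\cite{Yu20,HLY25}.
For superpolynomial $U\sigma$ it is larger than the table of~\cite{Yu20}.
In the cell-probe model the table is free, whatever $U$ and $\sigma$ are.
Taking $\sigma=1$ and complementing if necessary, the theorem stores any bit string of known weight within five bits of its empirical entropy, with constant-time access.

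\paragraph{Constant redundancy.}
The term $\frac12\lg n$ is the gap between the empirical entropy and $\OPT$.
Our second dictionary closes it.
Here the preprocessing and query algorithms share a random seed, which is independent of the input and is not counted in the size.

\begin{theorem}\label{thm_rand}
Let $1\leq n<U$ and $n^*:=\min\{n,U-n\}$.
In the cell-probe model with $w=\Omega(\lg U+\lg\sigma)$, there is a dictionary with a shared random seed of $O(\lg U)$ bits whose expected size on every input is $\OPT+O(1)$.
For every seed, every query is answered correctly with
\[
  O\left(1+\lg\frac{\lg U}{\lg(U/n^*)}\right)
\]
probes.
The size exceeds $\OPT+t$ with probability $O(2^{-t/2})$.
\end{theorem}

The number of probes is constant when $U\geq n^{1+\delta}$ for a constant $\delta>0$, and it is always $O(\lg\lg U)$.
The expected size is optimal up to the additive constant: for each seed, fewer than $2^{s+1}$ inputs have encodings of at most $s$ bits.

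The ideal result would be a deterministic dictionary with $\OPT+O(1)$ bits and constant query time for all parameters.
We neither prove nor refute it.
Theorem~\ref{thm_det} misses it by $\frac12\lg n$ bits.
Theorem~\ref{thm_rand} needs the seed, bounds the size only probabilistically, and takes more than constant time on dense sets.
We make no claim about preprocessing time; Theorem~\ref{thm_rand} uses exhaustive search.

\subsection{Related work}

Fredman, Koml\'os and Szemer\'edi~\cite{FKS84} gave a constant-time dictionary of $O(n)$ words.
Brodnik and Munro~\cite{BM99} reached $(1+o(1))\OPT$ bits for membership, and Pagh~\cite{Pagh01} and Raman, Raman and Rao~\cite{RRR07} reduced the lower-order term.
Arrays, the case $n=U$, were solved by Dodis, P\v{a}tra\c{s}cu and Thorup~\cite{DPT10}.
Dynamic entropy-coded arrays were studied recently in~\cite{BHK26}, with much larger redundancy.

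For one-bit retrieval, where the set of keys need not be stored, Dietzfelbinger and Walzer~\cite{DW19} obtained redundancy $O(\lg n)$ and constant time with free randomness.
For word-size values, constant-time retrieval has redundancy $\Omega(n)$ unless it is stored jointly with other data~\cite{HKL25}.
P\v{a}tra\c{s}cu and Viola~\cite{PV10} showed that constant-time prefix sums require redundancy $n/\poly\lg n$.
Neither of our dictionaries computes prefix sums across the whole universe.

\subsection{Technical contributions}

Theorem~\ref{thm_det} follows the plan of~\cite{HLY25}: encode small buckets with Yu's rank structure, record each bucket's size in its first symbol, and store the variable-length encodings by solving a linear system.
The idea of making that system sparse by mixing it with other stored data is also due to~\cite{HLY25}.
We add two things.
First, we take the system to be the circuit of the fast Fourier transform, which works for every input and needs no hashing.
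Second, we write all buckets over just two alphabets, with total lengths known in advance.
In~\cite{HLY25} there is one alphabet for each bucket size, and each has its own overhead.
Our treatment of buckets of unusual size is Yu's~\cite{Yu20}.

Theorem~\ref{thm_rand} starts from the classical search for a perfect hash function in a random family~\cite{Meh82}, combined with quotienting~\cite{Pagh01}.
The new part is a family of \emph{permutations} whose size is optimal up to a constant factor, yet whose members can be evaluated from a few words of their index.
It is built from repeated shuffles of blocks, in the spirit of~\cite{Has06}.
We shorten the shared seed by Newman's argument~\cite{New91}.

\section{Overview}

\paragraph{The deterministic dictionary.}
Pretend that each element of $[U]$ is a key independently with probability $n/U$, and cut $[U]$ into buckets with polylogarithmically many expected keys.
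The ideal code length of a bucket is then an affine function of its number of keys, with some slope $\rho$.
We pick primes with $\lg Q_1-\lg Q_2\approx\rho$.
A bucket with $e$ more keys than expected is written as $\ell+e$ symbols of $\F_{Q_1}$ and $\ell-e$ symbols of $\F_{Q_2}$.
Since the number of keys is $n$, the total number of symbols of each kind is fixed.

It remains to store strings of slightly different lengths without pointers.
Most positions exist in every string.
We store the symbols at the other positions as evaluations of one polynomial, which interpolation provides whichever positions are present.
To make evaluation local, we write down the value of every gate of an FFT circuit.
This costs nothing, because each gate is offset by a symbol that had to be stored anyway.

\paragraph{Constant redundancy.}
The model above loses $\frac12\lg n$ bits because most of its codewords describe sets of the wrong size.
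To avoid this, we fix $n$ disjoint intervals of equal length and look for a permutation of $[U]$ that sends one key into each.
We store the index of the permutation and the position of each key in its interval.
Every memory state now describes exactly $n$ keys.
The permutation is a product of rounds, and in each round a single word of the index decides how a block is shuffled.
Indices that share words therefore give correlated permutations.
We show that these correlations change the second moment of the number of successful indices by only a constant factor.

\section{Preliminaries and Notations}

We write $[N]=\{0,\ldots,N-1\}$, $\lg=\log_2$, and $(N)_\ell=N(N-1)\cdots(N-\ell+1)$.
A \emph{digit of radix $A$} is an element of $[A]$.
The RAM has the usual arithmetic and bitwise operations, as in~\cite{Yu20}.
In the cell-probe model only memory accesses are charged.
The query algorithm knows $U,n$ and $\sigma$.

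We use FKS hash tables~\cite{FKS84}, and fusion trees~\cite{FW93} for constant-time predecessor search among $\poly\,w$ numbers.
We also use the following four results.

\begin{fact}[{\cite[Lemma 28]{Yu20}}]\label{f_rank}
Let $c,\epsilon>0$ be constants, $V\leq2^{\kappa/2}$ and $k\leq\kappa^c$.
A $k$-subset of $[V]$ can be encoded by a pair $(M,K)\in\{0,1\}^m\times[R]$, where $m$ and $R<2^{\kappa+1}$ depend only on $V,k,\kappa$, and
\[
  m+\lg R\leq\lg\binom Vk+k2^{-\kappa/2}.
\]
Given $V$, $k$ and a fixed table of size $2^{\epsilon\kappa}\poly\,\kappa$, membership and rank queries take constant time with words of $\Theta(\kappa)$ bits.
\end{fact}

\begin{fact}[\cite{DPT10}]\label{f_array}
An array of $N$ symbols from $[Q]$, with $N,Q\leq2^{O(w)}$, can be stored in $\lceil N\lg Q\rceil$ bits with constant access time.
This uses $O(\lg N)$ constants of $O(\lg(NQ))$ bits each, which depend only on $N$ and $Q$.
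\end{fact}

\begin{fact}[\cite{RRR07}]\label{f_rrr}
A $k$-subset of $[V]$ can be stored in $\lg\binom Vk+O(k+\lg\lg V)$ bits so that membership, and the rank of any member, can be computed in constant time.
\end{fact}

\begin{fact}[{\cite[Theorem 2]{Gal72}; see also \cite{BS16}}]\label{f_prime}
Fix an odd prime and $\epsilon>0$.
Let $q$ be a power of that prime, let $\gcd(a,q)=1$, and let $qx^{3/5+\epsilon}\leq h\leq x$.
Then $\psi(x+h;q,a)-\psi(x;q,a)\sim h/\varphi(q)$ as $x\to\infty$, where $\psi$ is Chebyshev's function.
\end{fact}

We apply Fact~\ref{f_prime} with $q=3^\kappa$, $x=2^\lambda$ and $h=2^{-\kappa-1}x$, where $8\kappa\leq\lambda\leq10\kappa$.
Then $h\geq qx^{5/8}$, while proper prime powers contribute only $\sqrt x\,\poly\lg x$ to $\psi$.
Hence, for large $\kappa$ and every such real $\lambda$,
\begin{equation}\label{e_prime}
  \text{there is a prime } Q\equiv1\pmod{3^\kappa}\text{ with }\lambda\leq\lg Q\leq\lambda+2^{-\kappa}.
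\end{equation}

\section{The Deterministic Dictionary}\label{s_det}

In this section we prove Theorem~\ref{thm_det}.
Let $\kappa:=4\lceil\lg(U\sigma)\rceil$.
We assume that $\kappa$ exceeds a large constant, since otherwise the input has bounded size and can be stored in $\OPT$ bits.
The construction rests on two lemmas, which are proved in Section~\ref{s_lemmas}.

\begin{lemma}[strings of variable length]\label{l_store}
Let $Q\leq2^{O(\kappa)}$ be a prime with $Q\equiv1\pmod{3^\kappa}$.
Let $X_1,\ldots,X_L$ be strings over $\F_Q$ with lengths in $[\ell-\Delta,\ell+\Delta]$, where $\Delta\geq1$, $7\Delta\kappa\leq\ell\leq2^{O(\kappa)}$ and $6\Delta L\leq3^\kappa$.
They can be stored in an array over $\F_Q$ with exactly $\sum_i|X_i|$ entries, so that any existing symbol $X_i[j]$ is computed from four entries in constant time.
The query algorithm uses a table of size $O(2^{\epsilon\kappa})$ determined by $Q$ and $\kappa$, and $O(1)$ parameters determined by $L,\ell,\Delta$ and $\sum_i|X_i|$.
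It does not need the individual lengths.
\end{lemma}

\begin{lemma}[change of radices]\label{l_recode}
Let $A_1,\ldots,A_r,B_1,\ldots,B_s$ be positive integers not exceeding $2^{11\kappa}$.
Suppose that all but $O(1)$ of the $B_j$ are at least $2^\kappa$, and that
\[
  \sum_j\lg B_j\geq\sum_i\lg A_i+3r2^{-\kappa}.
\]
Then there is an injection $\prod_i[A_i]\to\prod_j[B_j]$ under which each source digit is computed from $O(1)$ target digits in constant time, using a table of $O(r+s)$ words.
\end{lemma}

\paragraph{Costs.}
Let $p:=n/U\leq1/2$, $q:=1-p$ and $\rho:=\lg(\sigma q/p)\in[0,\kappa/4]$.
Write $\pi_V(k):=\binom Vkp^kq^{V-k}$, and define
\begin{equation}\label{e_cost}
  \cost(V,k):=V\lg\frac1q+k\rho=\lg\binom Vk+k\lg\sigma+\lg\frac1{\pi_V(k)}.
\end{equation}
The cost is additive over any partition of the universe.
We must achieve $Z+5$ bits, where $Z:=\cost(U,n)$.
The standard estimate $\pi_U(n)\geq1/\sqrt{8n}$ gives $Z+5\leq\OPT+\frac12\lg n+7$.

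\paragraph{Buckets.}
Let $B:=\kappa^9$ and $\Delta:=\kappa^6$.
If $n<2B$, we store $S$ by Fact~\ref{f_rank} and the values, in key order, by Fact~\ref{f_array}.
This takes at most $Z+3$ bits.
So assume $n\geq2B$.

Let $V:=\lceil B/p\rceil$ and $L:=\lfloor U/V\rfloor$, so that $1\leq L\leq n/B$.
Cut $[U]$ into $L$ consecutive buckets of sizes $V_1=\cdots=V_{L-1}=V$ and $V_L\in[V,2V)$.
Let $\mu_i:=\lfloor pV_i\rfloor$, which equals $B$ for $i<L$.
If bucket $i$ contains $k_i$ keys, put $e_i:=k_i-\mu_i$.
The bucket is \emph{good} if $|e_i|\leq\Delta$, and \emph{bad} otherwise.

\paragraph{The two alphabets.}
Let $\eta:=2^{-\kappa/3}$, and define an integer $\ell$ and a real $\lambda$ by
\[
  \ell:=\left\lfloor\frac{\cost(V,B)+\eta}{16\kappa+\rho}\right\rfloor,\qquad \ell\cdot(2\lambda+\rho)=\cost(V,B)+\eta.
\]
Since $B\leq\cost(V,B)\leq O(B\kappa)$, we have $\kappa^8/18\leq\ell\leq O(B)$ and $8\kappa\leq\lambda\leq9\kappa$.
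By~\eqref{e_prime}, there are primes $Q_1,Q_2\equiv1\pmod{3^\kappa}$ with
\[
  0\leq\lg Q_1-(\lambda+\rho)\leq2^{-\kappa},\qquad0\leq\lg Q_2-\lambda\leq2^{-\kappa}.
\]
These parameters satisfy the hypotheses of Lemma~\ref{l_store}, for any number of strings up to $L$.

\subsection{Encoding a good bucket}

Let $\tau_i:=\lceil\cost(V_i,\mu_i)-\cost(V,B)\rceil\geq0$, so that $\tau_i=0$ for $i<L$.

\begin{lemma}\label{l_bucket}
The keys and values of a good bucket $i$ can be encoded by a string $X_i\in\F_{Q_1}^{\ell+e_i}$, a string $Y_i\in\F_{Q_2}^{\ell-e_i}$, and a string of $\tau_i$ bits.
Any query to the bucket takes constant time, given access to these strings.
The query algorithm does not need to be told $e_i$.
\end{lemma}

\begin{proof}
Let $C_i:=(\ell+e_i)\lg Q_1+(\ell-e_i)\lg Q_2+\tau_i$ be the total length of the three strings in bits.
We have $(\ell+e_i)(\lambda+\rho)+(\ell-e_i)\lambda=\cost(V,B)+\eta+e_i\rho$ and $2\ell2^{-\kappa}\leq\eta$.
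Therefore
\begin{equation}\label{e_cap}
  \cost(V_i,k_i)+\eta\ \leq\ C_i\ \leq\ \cost(V_i,k_i)+2\eta+\mathbf 1[i=L].
\end{equation}

For each $k$ with $|k-\mu_i|\leq\Delta$, reserve an interval of $[Q_1]$ of length
\[
  H_k:=\lceil(Q_1-2\Delta-1)\,\pi_{V_i}(k)\rceil.
\]
These lengths sum to at most $Q_1$, so the intervals can be disjoint.
Also, $\lg H_k\geq\lg Q_1+\lg\pi_{V_i}(k)-2^{-\kappa}$.
The first symbol of $X_i$ will lie in the interval for $k_i$.

We now apply Lemma~\ref{l_recode}.
The target digits are the offset of this first symbol in its interval, all other symbols of $X_i$ and $Y_i$, and the $\tau_i$ bits cut into pieces of $\kappa$ bits.
At most two target radices are below $2^\kappa$.
By~\eqref{e_cost} and~\eqref{e_cap}, the logarithms of the target radices sum to at least
\[
  \lg\binom{V_i}{k_i}+k_i\lg\sigma+\eta-2^{-\kappa}.
\]
The source digits are the encoding $(M,K)$ from Fact~\ref{f_rank}, with $M$ cut into pieces of $\kappa$ bits, followed by the $k_i$ values in key order.
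There are $r=\poly\,\kappa$ of them, and the logarithms of their radices sum to at most
\[
  \lg\binom{V_i}{k_i}+k_i\lg\sigma+k_i2^{-\kappa/2}.
\]
Since $\eta=2^{-\kappa/3}\geq k_i2^{-\kappa/2}+(3r+1)2^{-\kappa}$, the lemma applies.

A query reads the first symbol of $X_i$ and finds its interval with a fusion tree.
This reveals $k_i$, and hence all radices.
From then on, any source digit is available in constant time.
The query tests membership by Fact~\ref{f_rank} and, for a key, reads the value at its rank.
\end{proof}

The first bit of the data structure tells whether any bucket is bad.

\subsection{No bad bucket}

\paragraph{Preprocessing algorithm.}
Encode every bucket by Lemma~\ref{l_bucket}.
Apply Lemma~\ref{l_store} once to $X_1,\ldots,X_L$ and once to $Y_1,\ldots,Y_L$.
Convert the two resulting arrays to bits by Fact~\ref{f_array}, and append the $\tau_L$ bits of the last bucket.

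\paragraph{Space analysis.}
The first bit and the two roundings in Fact~\ref{f_array} add at most three bits to $\sum_iC_i$.
By~\eqref{e_cap} and $2\eta L\leq1$, the size is at most $Z+5$.

\paragraph{Query algorithm.}
The two arrays have $L\ell+\sum_ie_i$ and $L\ell-\sum_ie_i$ entries.
Here $\sum_ie_i=n-\sum_i\mu_i$ does not depend on the input.
So all offsets, and all parameters needed by Lemma~\ref{l_store} and Fact~\ref{f_array}, can be kept in the lookup table.
A query computes its bucket and runs the algorithm of Lemma~\ref{l_bucket}, fetching each symbol in constant time.

\subsection{At least one bad bucket}

A bad bucket is so unlikely that its cost pays for pointers and stored constants.
We \emph{set aside} all bad buckets, and also the last bucket.
Let $b$ be the number of buckets set aside, and let $L':=L-b$.

\paragraph{Preprocessing algorithm.}
Each bucket that is set aside is stored on its own.
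Its keys are stored by Fact~\ref{f_rank} if $k_i\leq\kappa^{10}$, and by Fact~\ref{f_rrr} otherwise.
Its values are stored by Fact~\ref{f_array}, together with the $O(\kappa^2)$ bits of constants that this requires.

The number of remaining buckets with index above $L'$ equals the number of set-aside buckets with index at most $L'$.
Matching the two groups renumbers the remaining buckets as $1,\ldots,L'$ and moves at most $b$ of them.
An FKS table records the new number of each moved bucket.
For each set-aside bucket, it records $k_i$ and pointers to its data.
This table has $O(\kappa)$ bits per set-aside bucket.

The $L'$ remaining buckets are stored as in the previous subsection.
Now the offsets, parameters and constants depend on the input, so we store them explicitly in $O(\kappa^2)$ bits.

\paragraph{Space analysis.}
We have $B\leq pV_i\leq2B+1$.
For a bad bucket, the Chernoff bound gives
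\[
  \lg\frac1{\pi_{V_i}(k_i)}=\Omega(\Delta^2/B)=\Omega(\kappa^3).
\]
If $k_i>\kappa^{10}$, then $\pi_{V_i}(k_i)\leq(epV_i/k_i)^{k_i}=2^{-\Omega(k_i\lg\kappa)}$, which also outweighs the $O(k_i)$ term of Fact~\ref{f_rrr}.
By~\eqref{e_cost}, each bad bucket thus occupies at most $\cost(V_i,k_i)-\Omega(\kappa^3)$ bits, including its share of the FKS table.
If the last bucket is good, it exceeds its cost by $O(\kappa^2)$ bits.
The remaining buckets exceed their total cost by $O(\kappa^2)$ bits.
Since some bucket is bad, the size is at most $Z-\Omega(\kappa^3)+O(\kappa^2)\leq Z$.

\paragraph{Query algorithm.}
A query looks up its bucket in the FKS table.
It then either follows a pointer to a set-aside bucket, or learns the number of its bucket and continues as before.
Both take constant time.

\paragraph{Lookup table.}
The table contains those of Fact~\ref{f_rank} for the bucket sizes and all $k\leq\kappa^{10}$, those of Lemma~\ref{l_store} for $Q_1$ and $Q_2$, and $\poly\,\kappa$ further words.
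Its size is $2^{\epsilon\kappa}\poly\,\kappa$, which is $O((U\sigma)^\epsilon)$ after rescaling $\epsilon$.
This completes the proof of Theorem~\ref{thm_det}.

\section{Proofs of the Encoding Lemmas}\label{s_lemmas}

\begin{proof}[Proof of Lemma~\ref{l_store}]
Call the first $\ell-\Delta$ symbols of each string \emph{certain}, and the others \emph{optional}.
Let $N=3^h$ be the least power of three that is at least $2\Delta L$.
Then $N<6\Delta L$ and $h\leq\kappa$.
Number the $2\Delta L$ possible optional positions consecutively by elements of $[N]$.
Let $T\subseteq[N]$ be the set of those that are present, and let $M:=|T|$.
Fix $\omega\in\F_Q$ of order $3^\kappa$, and put $\omega_j:=\omega^{3^{\kappa-j}}$.

A \emph{gate} is a triple $(j,u,t)$ with $1\leq j\leq h$, $u\in[3^{h-j}]$ and $t\in[3^j]$.
There are $hN\leq6\Delta L\kappa\leq L(\ell-\Delta)$ gates.
So we can assign a different certain symbol $y(j,u,t)$ to each gate, by listing both in lexicographic order.
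Given $z_0,\ldots,z_{M-1}\in\F_Q$, set $z_u:=0$ for $M\leq u<N$.
Define $c(0,u,0):=z_u$ and
\begin{equation}\label{e_gate}
  c(j,u,t):=y(j,u,t)+\sum_{s=0}^2\omega_j^{st}\;c\bigl(j-1,\ u+s3^{h-j},\ t\bmod3^{j-1}\bigr).
\end{equation}
If all $y$ were zero, induction on $j$ would give $c(j,u,t)=\sum_{i\in[3^j]}z_{u+i3^{h-j}}\,\omega_j^{it}$.
By linearity, in general
\[
  c(h,0,t)=\sum_{i<M}z_i\,\omega_h^{it}+\nu_t,
\]
where $\nu_t$ depends only on the certain symbols.
The $M$ points $\omega_h^t$ with $t\in T$ are distinct.
By interpolation, we can choose $z_0,\ldots,z_{M-1}$ so that $c(h,0,t)$ equals optional symbol number $t$ for every $t\in T$.

The array consists of $z_0,\ldots,z_{M-1}$, the $hN$ gate values, and the $L(\ell-\Delta)-hN$ unassigned certain symbols.
It has $M+L(\ell-\Delta)=\sum_i|X_i|$ entries.
An optional or unassigned symbol is a single entry.
An assigned symbol is recovered from at most four entries by~\eqref{e_gate}.
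Addresses follow from $h$, $M$ and a table of powers of three.
Any power of $\omega$ is a product of $O(1/\epsilon)$ table entries, one for each group of $\lfloor\epsilon\kappa\rfloor$ bits of the exponent.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_recode}]
We use a chain of carries, as in~\cite{DPT10}.
Let $G:=2^{11\kappa}$.
Starting from the right, merge the source digits into groups whose radices lie in $[2^{2\kappa+1}G,\,2^{2\kappa+1}G^2)$.
The digits left over form a carry $c_0$ of radix $K_0<2^{2\kappa+1}G$.
Rename the groups $a_1,\ldots,a_{r'}$ and their radices $A_1,\ldots,A_{r'}$.
We maintain that, before step $i$, the unused target radices have product at least
\[
  K_{i-1}\cdot A_i\cdots A_{r'}\cdot(1+2^{-\kappa})^{2(r'-i+1)}.
\]
For $i=1$ this follows from the hypothesis.

In step $i$, take the longest run of next unused target digits whose radices have product $T_i\leq K_{i-1}A_i2^{-\kappa}$.
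By the invariant, the run does not use all remaining digits, so $T_i>K_{i-1}A_i2^{-\kappa}/G$.
Put $X_i:=\lfloor T_i/K_{i-1}\rfloor$ and $K_i:=\lceil A_i/X_i\rceil$.
Then $X_i\geq2^\kappa$ and $2^\kappa\leq A_i/X_i\leq2^{\kappa+1}G$.
Write the number $c_{i-1}X_i+(a_i\bmod X_i)<T_i$ into the run, and let $c_i:=a_i\Div X_i<K_i$.
The invariant is preserved, because
\[
  T_iK_i\leq K_{i-1}(X_i+1)(A_i/X_i+1)\leq K_{i-1}A_i(1+2^{-\kappa})^2.
\]
After the last step, write $c_{r'}$ into the shortest run that can hold it, and set the remaining digits to zero.

Every run has product $2^{O(\kappa)}$, and therefore consists of $O(1)$ digits.
The group $a_i$ is recovered from runs $i$ and $i+1$, and $c_0$ from the first run.
The table lists the runs, the numbers $X_i$, and the place of each source digit in its group.
\end{proof}

\section{Perfect Hashing with Constant Redundancy}\label{s_rand}

We derive Theorem~\ref{thm_rand} from a statement about two-sided perfect hashing, the primitive introduced in~\cite{Yu20}.
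The notation of this section is independent of the previous two.

\begin{lemma}\label{l_hash}
Let $1\leq n\leq U/2$.
There is a distribution over deterministic cell-probe schemes, with $w=\Omega(\lg U)$, such that for each $n$-set $S\subseteq[U]$ the following holds with probability at least $1/7$.
The scheme stores $S$ in a string of fixed length at most $\lg\binom Un+2$, which defines bijections $S\to[n]$ and $[U]\setminus S\to[U-n]$.
Given $x$, it decides whether $x\in S$ and computes the image of $x$ with $O\bigl(1+\lg\frac{\lg U}{\lg(U/n)}\bigr)$ probes.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm_rand}]
Apply Lemma~\ref{l_hash} to the smaller of $S$ and its complement.
In either case we get a bijection $S\to[n]$, and we store the values in that order by Fact~\ref{f_array}.
If the scheme succeeds, this takes at most $\OPT+3$ bits.

Take a prime $K\in[100U,200U]$ and sample $K$ independent schemes.
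For a fixed $S$, fewer than $K/14$ of them succeed with probability at most $e^{-K/56}<2^{-U}$.
So we can fix a list of $K$ schemes of which at least $K/14$ succeed on every $S$.

The shared seed is a uniformly random pair $(u,v)\in\F_K^2$ with $u\neq0$.
The preprocessing algorithm finds the least $J\geq1$ for which scheme $uJ+v$ succeeds; one exists with $J\leq K$.
It writes $J$ in a prefix-free code of $2\lfloor\lg J\rfloor+1$ bits, followed by the encoding under that scheme.
A query reads $J$ with $O(1)$ probes and then runs the scheme.

Any two trials use a uniformly random pair of distinct schemes, so their successes are not positively correlated.
Chebyshev's inequality gives $\Pr[J>j]\leq14/j$.
The bounds on the expected size and on its tail follow.
\end{proof}

The rest of this section proves Lemma~\ref{l_hash}.
We assume that $n$ exceeds a large absolute constant.
Otherwise an optimal encoding of $S$ fits in $O(1)$ words, and a query reads all of it.

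\subsection{The scheme}

Let $D:=\lfloor U/n\rfloor\geq2$.
Let $\cT$ be the family of $n$-sets that contain exactly one element of each interval $\{sD,\ldots,sD+D-1\}$, $s\in[n]$.
Define
\[
  P:=D^n\Big/\binom Un,\qquad b:=\lceil\lg(1/P)\rceil.
\]
We have $\binom Un\leq(e(D+1))^n$.
Choosing two elements from each of $\lfloor n/2\rfloor$ pairs of intervals, and one from the last interval if $n$ is odd, shows that $\binom Un\geq(3/2)^{\lfloor n/2\rfloor}D^n$.
Hence $n/4\leq b\leq3n$.

Fix the constants $\gamma:=2^{-28}$, $\alpha:=\gamma^4$ and $r:=576/\alpha$, and let $g:=\lceil(192/\alpha)\lg n\rceil$.
An \emph{index} is a string $z\in\{0,1\}^b$.
We cut it into $m:=\lfloor b/g\rfloor$ \emph{pieces} of $g$ or $g+1$ bits each.
A piece is read with $O(1)$ probes, and
\begin{equation}\label{e_m}
  g/3\leq n/m\leq8g.
\end{equation}

A \emph{round of width $a$} consists of the following independent random choices:
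\begin{itemize}
\item a uniformly random collection of $\lfloor U/a\rfloor$ disjoint \emph{blocks} of size $a$ in $[U]$;
\item for each block, a uniformly random \emph{address} in $[m]$;
\item for each block and each possible content of a piece, a uniformly random permutation of the block.
\end{itemize}
Given $z$, the round permutes each block according to the piece of $z$ at its address.
Elements in no block stay in place.
The set of widths is
\[
  \cA:=\{2\}\cup\{a=2^{2^j}:\ j\geq0,\ D^{1/4}<a\leq\sqrt U\},
\]
and its size is $O\bigl(1+\lg\frac{\lg U}{\lg(U/n)}\bigr)$.
The scheme consists of a uniformly random permutation of $[U]$, followed by $r$ independent rounds of each width in $\cA$.
Let $\Pi_z$ be the permutation of $[U]$ obtained by applying all of these with index $z$.

\paragraph{Preprocessing algorithm.}
Search for $z$ with $\Pi_z(S)\in\cT$.
Store $z$.
For each $s\in[n]$, let $o_s\in[D]$ be the offset of the element of $\Pi_z(S)$ in interval $s$, and store these offsets by Fact~\ref{f_array}.
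The size is $b+\lceil n\lg D\rceil\leq\lg\binom Un+2$.

\paragraph{Query algorithm.}
Compute $y:=\Pi_z(x)$, reading at most one piece per round.
If $y\geq nD$, then $x\notin S$ and its image is $y-n$.
Otherwise let $s:=y\Div D$ and read $o_s$.
If $y\bmod D=o_s$, then $x\in S$ and its image is $s$.
If not, then $x\notin S$ and its image is $y-s-\mathbf 1[o_s<y\bmod D]$.
Thus the image of a non-key is the position of $y$ in the complement of $\Pi_z(S)$, and both maps are bijections.

\medskip
Let $X$ be the number of indices $z$ with $\Pi_z(S)\in\cT$.
Each $\Pi_z(S)$ is a uniformly random $n$-set, so $\E X=2^bP$.
Since $\Pr[X>0]\geq(\E X)^2/\E X^2$, it remains to prove that $\E X^2\leq7(\E X)^2$.

\subsection{Correlation between two indices}

We use the standard decomposition of functions on $n$-subsets of $[U]$, for $n\leq U/2$ (see, e.g.,~\cite{Dia88}).
Under the uniform measure, this space is an orthogonal sum $E_0\oplus\cdots\oplus E_n$ of pairwise non-isomorphic, absolutely irreducible representations of the symmetric group.
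The isomorphism type of $E_\ell$ does not depend on $n$, and its dimension is $d_\ell=\binom U\ell-\binom U{\ell-1}$.
It is spanned by the products $\prod_{i=1}^\ell(x_{u_i}-x_{v_i})$ over $2\ell$ distinct points, where $x_u$ indicates membership of $u$.

Let $f$ be the indicator of $\cT$, let $f_\ell$ be its component in $E_\ell$, and let $W_\ell:=\|f_\ell\|^2/P^2$.
Then $\sum_\ell W_\ell=1/P$.

Fix indices $z,z'$ that agree in a $\beta$ fraction of their pieces.
Suppose that a round acts as $\Gamma$ under $z$ and as $\Gamma'$ under $z'$.
Then $G:=\Gamma'\Gamma^{-1}$ treats the blocks independently: each is fixed pointwise with probability $\beta$, and shuffled uniformly otherwise.
Let $M$ be the expectation of the operator by which $G$ acts on functions.
The law of $G$ is invariant under conjugation, so $M$ commutes with all permutations.
Moreover, $M$ is an average of orthogonal projections.
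Hence it acts on $E_\ell$ as a scalar $\lambda_\ell(a,\beta)\in[0,1]$, where $a$ is the width.

Write $\Pi_{z'}\Pi_z^{-1}=\cdots\Gamma_2'\,(\Gamma_1'\Gamma_1^{-1})\,\Gamma_2^{-1}\cdots$, where the subscripts number the rounds.
Take expectations from the inside out.
Each $M$ commutes with the factors around it, so the expected operator is the product of the operators $M$ of all rounds.
Because of the initial permutation, $\Pi_z(S)$ is uniform and independent of the rounds.
It follows that
\begin{equation}\label{e_moment}
  \frac{\E X^2}{(\E X)^2}=\mathop{\E}_{z,z'}\ \sum_{\ell=0}^nW_\ell\,\Lambda_\ell(\beta),\qquad\text{where }\Lambda_\ell(\beta):=\prod_{a\in\cA}\lambda_\ell(a,\beta)^r,
\end{equation}
and $z,z'$ are independent and uniform.

\begin{claim}\label{c_weight}
$W_\ell\leq(9n)^\ell/\ell!$.
\end{claim}
\begin{proof}
Consider the random step that keeps a uniformly random $\ell$-subset of an $n$-set and completes it to a uniformly random $n$-set.
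Its operator is $N=I^{\mathsf T}I\big/\bigl(\binom n\ell\binom{U-\ell}{n-\ell}\bigr)$, where $I$ is the inclusion matrix of $\ell$-sets in $n$-sets.
So $N$ is positive semidefinite and commutes with permutations.

Let $h=\prod_i(x_{u_i}-x_{v_i})\in E_\ell$.
For an $\ell$-set $T$, the sum of $h$ over the $n$-sets containing $T$ is $\binom{U-2\ell}{n-\ell}h(T)$; it cancels whenever $T$ misses a pair.
The sum of $h(T)$ over the $\ell$-subsets $T$ of an $n$-set $A$ is $h(A)$.
Thus the eigenvalue of $N$ on $E_\ell$ is
\[
  \nu=\frac{\binom{U-2\ell}{n-\ell}}{\binom n\ell\binom{U-\ell}{n-\ell}}=\frac{(U-n)_\ell}{\binom n\ell\,(U-\ell)_\ell}\geq\frac{(2e)^{-\ell}}{\binom n\ell},
\]
where we used $(U-n)_\ell\geq((U-n)/e)^\ell$ and $U-n\geq U/2$.
Any $\ell$ elements of a set in $\cT$ have $D^{n-\ell}$ completions in $\cT$.
Therefore
\[
  \nu W_\ell\leq\frac{\langle f,Nf\rangle}{P^2}=\frac{D^{n-\ell}}{P\binom{U-\ell}{n-\ell}}=\frac{(U)_\ell}{D^\ell\,(n)_\ell}\leq\frac{(3n/2)^\ell}{(n)_\ell}.
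\]
Dividing by $\nu$ gives $W_\ell\leq(3en)^\ell/\ell!$.
\end{proof}

\begin{claim}\label{c_eigen}
For $1\leq\ell\leq n$,
\begin{enumerate}
\item[(i)] $\lambda_\ell(2,\beta)\leq(\ell+1)\,e^{-(1-\beta)\ell/32}$;
\item[(ii)] $\lambda_\ell(a,\beta)\leq\bigl(2^{13}(\beta+1/a)\bigr)^{\ell/4}$ whenever $a^2\leq U/\ell$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $T$ be an $\ell$-set.
On functions on $\ell$-sets, $M$ has trace $\binom U\ell\Pr[G(T)=T]$.
This trace is also $\sum_{j\leq\ell}d_j\lambda_j\geq d_\ell\lambda_\ell$.
Since $\binom U\ell/d_\ell=1+\ell/(U-2\ell+1)$, we get
\[
  \lambda_\ell\leq(\ell+1)\Pr[G(T)=T].
\]

For (i), repeat the following $\lceil\ell/4\rceil$ times: take an unexposed element of $T$, and expose its block and the action of $G$ on it.
In each step, at least $U-\ell-\ell/4\geq U/4$ unexposed elements lie outside $T$.
So the chosen element is paired with one of them with conditional probability at least $1/4$.
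The pair is then swapped with probability $(1-\beta)/2$, which forces $G(T)\neq T$.
Thus $\Pr[G(T)=T]\leq(1-(1-\beta)/8)^{\ell/4}$.

For (ii), we may fix the blocks and draw the elements of $T$ at random, one at a time.
Call an element \emph{crowded} if it lies in no block or in the block of an earlier element.
This has conditional probability at most $a\ell/(U-\ell)\leq2/a$.
So the probability that at least $\ell/4$ elements are crowded is at most $2^\ell(2/a)^{\ell/4}=(32/a)^{\ell/4}$.
Otherwise, at least $\ell/2$ blocks contain exactly one element of $T$.
These elements must all stay in place, and each does so independently with probability $\beta+(1-\beta)/a$.
Altogether, $\Pr[G(T)=T]\leq2\,(32(\beta+1/a))^{\ell/4}$.
The bound follows from $2(\ell+1)\leq4^\ell$.
\end{proof}

\subsection{Bounding the second moment}

Let $z$ and $z'$ agree in $i=\beta m$ pieces and differ in $d=m-i$ pieces.
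We split~\eqref{e_moment} into three parts.
All eigenvalues lie in $[0,1]$, so in each part we may keep only the rounds of one width.

\paragraph{Levels $\ell>\alpha n$.}
We use width $2$.
For $d\geq1$, Claim~\ref{c_eigen}(i), \eqref{e_m} and the choice of $g$ give
\[
  \lambda_\ell(2,\beta)\leq(n+1)\,e^{-\alpha gd/96}\leq e^{-\alpha gd/192}.
\]
Hence $\Lambda_\ell(\beta)\leq2^{-3gd}$, which also holds for $d=0$.
The probability that exactly $d$ pieces differ is at most $m^d2^{(g+1)d}2^{-b}\leq2^{2gd}P$.
Since $\sum_\ell W_\ell=1/P$, these levels contribute at most $\sum_{d\geq0}2^{-gd}\leq2$.

\paragraph{Levels $\ell\leq\alpha n$, with $\beta>\gamma$.}
By~\eqref{e_m}, the event $\beta>\gamma$ has probability at most $2^m2^{-\gamma gm}\leq2^{-\gamma n/16}$.
By Claim~\ref{c_weight},
\[
  \sum_{\ell\leq\alpha n}W_\ell\leq(9/\alpha)^{\alpha n}\sum_\ell\frac{(\alpha n)^\ell}{\ell!}\leq(9e/\alpha)^{\alpha n}\leq2^{\gamma n/16}.
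\]
This part contributes at most $1$.

\paragraph{Levels $\ell\leq\alpha n$, with $\beta\leq\gamma$.}
For $\ell\geq1$, choose $a=2^{2^j}$ with $a^2\leq U/\ell<a^4$.
Then $a\in\cA$ and $1/a\leq(\ell/n)^{1/4}$.
Let $\xi:=\max\{\beta,(\ell/n)^{1/4}\}\leq\gamma$.
Claim~\ref{c_eigen}(ii) gives $\lambda_\ell(a,\beta)\leq(2^{14}\xi)^{\ell/4}\leq\xi^{\ell/8}$.
As $r\geq64$, we obtain $\Lambda_\ell(\beta)\leq\xi^{8\ell}\leq\beta^{2\ell}+(\ell/n)^{2\ell}$.
By Claim~\ref{c_weight},
\[
  \sum_{\ell\leq\alpha n}W_\ell\Lambda_\ell(\beta)\ \leq\ e^{9n\beta^2}+\sum_{1\leq\ell\leq\alpha n}(9e\ell/n)^\ell\ \leq\ 2^{gi/2}+1.
\]
The last step uses $9n\beta^2\leq72\gamma gi\leq gi/4$, which follows from~\eqref{e_m}.
Exactly $i$ pieces agree with probability at most $\binom mi2^{-gi}$.
So this part contributes at most $(1+2^{-g/2})^m+1\leq e+1$.

\medskip
The three parts add up to at most $4+e<7$.
This proves Lemma~\ref{l_hash}, and with it Theorem~\ref{thm_rand}.

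\section{Discussions and Open Problems}

The main question left open is whether a deterministic dictionary can have redundancy $o(\lg n)$ and constant query time.
Theorem~\ref{thm_rand} limits how one could prove that it cannot.
When $U\geq n^{1+\delta}$, fixing the seed gives, for any input distribution, a deterministic constant-probe dictionary of expected size $\OPT+O(1)$.
A lower bound in this range would therefore have to be a worst-case one.

For dense sets, such as $U=2n$, even the randomized question remains open.
We obtain constant redundancy with $O(\lg\lg n)$ probes, and redundancy $\frac12\lg n+O(1)$ with $O(1)$ probes.

It would also be interesting to implement Theorem~\ref{thm_rand} on a word RAM with efficient preprocessing, and to shrink the lookup table of Theorem~\ref{thm_det} to polylogarithmic size.

\end{document}
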